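# A counterexample to Shapiro's conjecture on geodetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** A graph is geodetic if any two vertices are joined by exactly one shortest path. Shapiro asked in 1997 whether every group with a locally finite geodetic Cayley graph is a free product of finite and infinite cyclic groups. We show that the answer is no. There are continuum many groups with a 7-regular geodetic Cayley graph that are not finitely presented and contain an infinite torsion subgroup. The construction also gives finite 2-connected geodetic graphs of minimum degree at least three and arbitrarily large diameter, answering a question of Etgar and Linial.

## 1. Introduction

A group is *geodetic* if its Cayley graph for some finite symmetric generating set is geodetic. It is *plain* if it is a free product of finitely many finite groups and copies of $\mathbb Z$. Plain groups are geodetic and virtually free. Shapiro [Sh] asked whether every geodetic group is plain. The affirmative statement is known as Shapiro's conjecture.

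### Previous results

- Shapiro [Sh] settled the virtually cyclic case.
- Papasoglu [P] proved that hyperbolic geodetic groups are virtually free. Elder, Piggott and Townsend [EPT] extended this to Cayley graphs with boundedly many geodesics between any two vertices.
- Elder and Piggott [EP] proved plainness for groups given by finite inverse-closed convergent length-reducing rewriting systems with left-hand sides of length at most three.
- Carvalho [C] found a non-plain virtually free group with at most *two* geodesics between any two vertices. His paper, from October 2026, records as open both Shapiro's conjecture and the weaker question of whether every geodetic group is hyperbolic.

The preprint [EGPST] states that every geodetic group is virtually free. Our examples contradict that statement. Section 6 identifies the step of its proof that fails.

For finite graphs, Etgar and Linial [EL, Problem 2] asked whether a 2-connected geodetic graph of minimum degree at least 3 can have arbitrarily large diameter. They report 5 as the largest known value, following Bridgland and Srinivasan–Opatrny–Alagar.

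### New results

**Theorem A.** *There is a group $K=(V\rtimes F_2)*\mathbb Z$, where $V$ is an infinite elementary abelian 2-group and $F_2$ is free of rank two, that has a 7-regular geodetic Cayley graph. The group $K$ is not finitely presented. In particular it is not hyperbolic, not virtually free and not plain.*

*There are $2^{\aleph_0}$ pairwise non-isomorphic such groups. Hence some geodetic groups have unsolvable word problem.*

**Theorem B.** *For every prime power $q$ and every $r\ge1$, there is a finite 2-connected geodetic graph with minimum degree $q$, maximum degree at most $2q$, and diameter at least $2r$.*

We do not decide whether finitely presented, or virtually free, geodetic groups are plain.

### Overview

Webster and Winchester [WW] showed that non-Busemann points in the metric boundary of a Cayley graph correspond to arbitrarily large *rigid triples* with one short side. These arise from two nearby vertices whose geodesics to distant targets never share a tail.

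For geodetic Cayley graphs, their criterion detects exactly the failure of virtual freeness (Proposition 7). The graph we build has such triples at every scale. It is a quotient of the lamplighter graph of a tree, in which every nonzero lamp configuration equals a single lit lamp.

The proof of Theorem A occupies Sections 2–4. It uses only linear algebra and standard facts about presentations and groups acting on trees [Se].

## 2. A projective space on a tree

Fix a prime power $q$. Theorem A needs only $q=2$.

Let $T$ be the $(q+1)$-regular tree, with metric $d$. View it as the universal cover of the graph with two vertices joined by $q+1$ edges. The deck group $H$ is free of rank $q$ and acts simply transitively on each of the two colour classes of $T$. Let $P$ be one colour class, and call its elements *points*.

For a vertex $c$ and an integer $r\ge-1$, call $(c,r)$ *admissible* if $c\in P$ and $r$ is even, or $c\notin P$ and $r$ is odd. For admissible $(c,r)$ put
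$$X(c,r)=\{p\in P: d(c,p)\le r\}.$$
Thus $X(c,-1)=\varnothing$ and $X(c,0)=\{c\}$. If $r\ge1$ and $c_0,\dots,c_q$ are the neighbours of $c$, then
$$X(c,r)=\bigcup_{i=0}^q X(c_i,r-1),\qquad X(c_i,r-1)\cap X(c_j,r-1)=X(c,r-2)\quad(i\ne j).\tag{1}$$
For the second identity, note that every vertex is farther from at least one of $c_i,c_j$ than from $c$.

The identities (1) are also satisfied by the $q+1$ hyperplanes through a codimension-two subspace of a projective space over $\mathbb F_q$. The next proposition turns this coincidence into a linear structure.

**Proposition 1.** *There are an $\mathbb F_q$-vector space $V$ with a linear $H$-action, and an $H$-equivariant bijection $p\mapsto\ell_p$ from $P$ to the set of all one-dimensional subspaces of $V$, with the following property. For every admissible $(c,r)$, the set*
$$W(c,r)=\{0\}\cup\bigcup_{p\in X(c,r)}\ell_p$$
*is a subspace of dimension $r+1$.*

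*Proof.* Let $M$ be the vector space with basis $P$, on which $H$ acts by permuting the basis. Let $M(c,r)$ be the span of $X(c,r)$. By induction on $r$ we construct subspaces $N(c,r)\le M(c,r)$ such that:

- **(a)** $Q(c,r)=M(c,r)/N(c,r)$ has dimension $r+1$. Sending $p$ to the span of its image is a bijection from $X(c,r)$ to the set of one-dimensional subspaces of $Q(c,r)$.
- **(b)** If $r\ge0$ and $c'$ is adjacent to $c$, then $N(c,r)\cap M(c',r-1)=N(c',r-1)$.
- **(c)** $hN(c,r)=N(hc,r)$ for all $h\in H$.

For $r=-1$ and $r=0$, take $N(c,r)=0$.

Let $r\ge1$. Choose one vertex $c$ with $(c,r)$ admissible, and let $c_0,\dots,c_q$ be its neighbours. By (a) and (b), the space $Q=Q(c,r-2)$ embeds naturally as a hyperplane in each $Q(c_i,r-1)$.

Put $E=Q\oplus\mathbb F_q^2$, and let $E_0,\dots,E_q$ be the hyperplanes of $E$ containing $Q$. Choose isomorphisms
$$\varphi_i:Q(c_i,r-1)\longrightarrow E_i$$
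that are the identity on $Q$. The resulting maps $M(c_i,r-1)\to E$ agree on $X(c,r-2)$. By (1) they combine into a linear map $\pi:M(c,r)\to E$. Define $N(c,r)=\ker\pi$.

Under $\pi$, the points of $X(c,r-2)$ correspond bijectively to the one-dimensional subspaces of $Q$. The remaining points of $X(c_i,r-1)$ correspond bijectively to the one-dimensional subspaces of $E_i$ not contained in $Q$. Since the sets $E_i\setminus Q$ partition $E\setminus Q$, property (a) holds. Property (b) holds because each $\varphi_i$ is injective.

Now set $N(hc,r)=hN(c,r)$ for $h\in H$. This is well defined and covers the colour class of $c$, because $H$ acts simply transitively on that class. Properties (a) and (b) are preserved by translation, since (c) holds at the earlier levels. This completes the induction.

Write $(c',r')\preceq(c,r)$ if $d(c,c')+r'\le r$. This is a directed order on admissible pairs. If $(c',r')\preceq(c,r)$, then by parity there is a walk of length exactly $r-r'$ from $c'$ to $c$. Applying (b) along it gives
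$$N(c,r)\cap M(c',r')=N(c',r').$$
Hence $N=\bigcup N(c,r)$ is an $H$-invariant subspace of $M$, and $N\cap M(c,r)=N(c,r)$. So $V=M/N$ is the directed union of the spaces $Q(c,r)$. Let $\ell_p$ be the span of the image of $p$. The assertions now follow from (a). ∎

**Lemma 2.** *The construction yields $2^{\aleph_0}$ different subspaces $N\le M$.*

*Proof.* It suffices to show that, whatever the earlier choices, there are at least two possibilities for $N(c,r)$ at each level $r\ge2$.

At such a level $Q\neq0$, so $E_0$ has a nonidentity automorphism fixing $Q$ pointwise. Compose $\varphi_0$ with it and keep the other $\varphi_i$. This gives a map $\pi'\ne\pi$.

If $\ker\pi'=\ker\pi$, then $\pi'=\alpha\pi$ for some $\alpha\in GL(E)$. This $\alpha$ fixes $E_1+E_2=E$ pointwise, so $\pi'=\pi$, a contradiction. ∎

Fix any $V$ as in Proposition 1. Every bi-infinite geodesic of $T$ provides coordinates on $V$. Intervals with integer endpoints will always be sets of integers.

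**Lemma 3.** *Let $(z_j)_{j\in\mathbb Z}$ be a bi-infinite geodesic in $T$, and let $D=\{j:z_j\in P\}$, a residue class modulo 2. Choose $0\ne e_j\in\ell_{z_j}$ for each $j\in D$. If $(z_k,r)$ is admissible and $r\ge0$, then*
$$\{e_j: j\in D\cap[k-r,k+r]\}$$
*is a basis of $W(z_k,r)$. Consequently $\{e_j:j\in D\}$ is a basis of $V$.*

*Proof.* The case $r=0$ is clear. For $r\ge1$, the spaces $W(z_{k-1},r-1)$ and $W(z_{k+1},r-1)$ are distinct hyperplanes of $W(z_k,r)$ by (1), so they span it. By induction the $r+1$ listed vectors span $W(z_k,r)$, which has dimension $r+1$. Finally, the spaces $W(z_k,r)$ exhaust $V$. ∎

## 3. A geodetic graph

Let $\Gamma$ be the graph whose vertices are the pairs $(v,x)$, with $v\in V$ and $x$ a vertex of $T$. It has two kinds of edges:

- a **move** joins $(v,x)$ to $(v,x')$ whenever $x,x'$ are adjacent in $T$;
- a **switch at $p$** joins $(v,p)$ to $(v+u,p)$ whenever $p\in P$ and $0\ne u\in\ell_p$.

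Vertices over $P$ have degree $2q$, and the others have degree $q+1$. The group $G=V\rtimes H$ acts on $\Gamma$ by
$$(w,h)\cdot(v,x)=(w+hv,hx).$$
The action on vertices is free and has two orbits.

**Theorem 4.** *The graph $\Gamma$ is geodetic.*

*Proof.* After translating by an element of $V$, it suffices to consider paths from $(0,x)$ to $(v,y)$. Put $n=d(x,y)$. Extend the segment $[x,y]$ to a bi-infinite geodesic $(z_j)$ with $z_0=x$ and $z_n=y$. Use the basis of Lemma 3, and write $\operatorname{supp}w\subset D$ for the support of a vector $w$ in this basis.

**Step 1: intervals.** Call a nonempty interval $[a,b]$ *allowed* if $a,b\in D$ and $0\le a+b\le2n$. Equivalently, it has the form $[k-r,k+r]$ with $0\le k\le n$ and $(z_k,r)$ admissible. Its cardinality is then $2r+1$.

For $j\in D$ define the allowed interval
$$J(j)=\begin{cases}[j,-j]&\text{if } j<0,\\ \{j\}&\text{if }0\le j\le n,\\ [2n-j,j]&\text{if } j>n.\end{cases}$$
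We use two observations.

**(i)** *Every allowed interval $[a,b]$ containing $j$ contains $J(j)$.* Indeed, if $j<0$ then $b\ge-a\ge-j$. If $j>n$ then $a\le2n-b\le2n-j$.

**(ii)** *A finite union of allowed intervals is a disjoint union of allowed intervals in exactly one way.* For existence, the union of two intersecting allowed intervals is allowed: either one contains the other, or the centre of the union lies between their centres. For uniqueness, two disjoint allowed intervals are separated by at least one integer, since all endpoints lie in $D$. So the pieces must be the maximal runs of consecutive integers. We call them the *components*.

Put
$$U=\bigcup_{j\in\operatorname{supp}v}J(j).$$
We show that
$$d_\Gamma\big((0,x),(v,y)\big)=n+|U|,\tag{2}$$
and that only one path has this length.

**Step 2: upper bound.** For a component $I=[k-r,k+r]$ of $U$, let $v_I$ be the part of $v$ supported in $I$. It is nonzero, and it lies in $W(z_k,r)$ by Lemma 3. Hence $v_I\in\ell_{p_I}$ for a unique point $p_I$, and $d(z_k,p_I)\le r$.

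Move along $[x,y]$. On reaching the vertex $z_k$ at the centre of a component $I$, move to $p_I$, add $v_I$ by one switch, and return to $z_k$. This defines a path $\omega_0$ from $(0,x)$ to $(v,y)$ of length at most
$$n+\sum_I|I|=n+|U|.$$

**Step 3: lower bound.** Let $\omega$ be any path from $(0,x)$ to $(v,y)$. Its moves trace a walk in $T$ from $x$ to $y$.

Say that a switch at $p$ *lies over* $k\in[0,n]$ if $z_k$ is the vertex of $[x,y]$ nearest to $p$. Let $C$ be the set of $k$ over which $\omega$ has a switch. For $k\in C$ define:

- $p_k$, a location of a switch over $k$ that is farthest from $z_k$;
- $r_k=d(z_k,p_k)$ and $I_k=[k-r_k,k+r_k]$;
- $w_k$, the sum of the vectors added by all switches over $k$.

Since $p_k\in P$, the interval $I_k$ is allowed. We have $w_k\in W(z_k,r_k)$, so $\operatorname{supp}w_k\subset I_k$ by Lemma 3. As $v=\sum_{k\in C}w_k$, the intervals $I_k$ cover $\operatorname{supp}v$. By (i), they cover $U$.

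The walk crosses each edge of $[x,y]$ at least once, and each edge of each $[z_k,p_k]$ at least twice. These segments are pairwise edge-disjoint. Moreover, $\omega$ has at least $|C|$ switches. Therefore
$$|\omega|\ \ge\ n+\sum_{k\in C}(2r_k+1)\ =\ n+\sum_{k\in C}|I_k|\ \ge\ n+|U|.\tag{3}$$
Together with Step 2, this proves (2).

**Step 4: uniqueness.** Suppose $\omega$ is a geodesic, so that both inequalities in (3) are equalities.

Equality in the second says that the $I_k$ are pairwise disjoint with union $U$. By (ii) they are the components of $U$. This determines $C$ and each $r_k$. Since $v=\sum w_k$ and $\operatorname{supp}w_k\subset I_k$, it also forces $w_k=v_{I_k}$.

Equality in the first says that there is exactly one switch over each $k\in C$. That switch adds $v_{I_k}$, so it takes place at $p_k=p_{I_k}$.

It also says that the walk crosses each edge of $[x,y]$ once, each edge of each $[z_k,p_k]$ twice, and no other edge. There is only one such walk, because at most one side segment is attached at each $z_k$. This walk visits each $p_k$ exactly once, so the times of the switches are determined too. Hence $\omega=\omega_0$. ∎

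## 4. Proof of Theorem A

The action of $G$ on $\Gamma$ has two vertex orbits. Adding a free factor turns it into a Cayley graph.

Fix $o\in P$, with neighbours $o_0,\dots,o_q$. Write $o_i=h_io_0$ with $h_i\in H$. Then $h_0=1$, and $h_1,\dots,h_q$ is a free basis of $H$. Put
$$K=G*\langle s\rangle,\qquad S=(\ell_o\setminus\{0\})\cup\{(h_is)^{\pm1}:0\le i\le q\},$$
where $s$ has infinite order. The set $S$ is symmetric and has $3q+1$ elements. It generates $K$, because the $H$-translates of $\ell_o$ cover $V$.

**Proposition 5.** *The graph $\operatorname{Cay}(K,S)$ is geodetic.*

*Proof.* Every edge has the form $\{k,ku\}$ with $0\ne u\in\ell_o$, or the form $\{k,kh_is\}$. Assign it to the coset $kG$. This is unambiguous. In the first case both endpoints lie in $kG$. In the second, $k$ is the endpoint with the smaller exponent sum in $s$.

The edges assigned to $kG$ form a subgraph with vertex set $kG\sqcup kGs$, which we call a *piece*. The neighbours of $(0,o)$ in $\Gamma$ are the vertices $u\cdot(0,o)$ and $h_i\cdot(0,o_0)$, and every edge of $\Gamma$ meets the orbit of $(0,o)$. Hence
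$$g\cdot(0,o)\mapsto kg,\qquad g\cdot(0,o_0)\mapsto kgs\qquad(g\in G)$$
is an isomorphism from $\Gamma$ onto this piece.

Each vertex $k$ lies in exactly two pieces, those of $kG$ and $ks^{-1}G$. Consider the graph with vertex set $K/G$ and, for each $k\in K$, an edge joining these two cosets. It is the Bass–Serre tree of $K$, viewed as an HNN extension of $G$ over the trivial group.

Thus $\operatorname{Cay}(K,S)$ consists of copies of $\Gamma$ glued at cut vertices in the pattern of a tree. All simple paths between two given vertices pass through the same sequence of pieces and gluing vertices. Within each piece the shortest route is unique by Theorem 4. ∎

The group $K$ contains the infinite torsion group $V$. So it is not virtually free, and hence not plain. This already disproves Shapiro's conjecture.

**Proposition 6.** *Neither $G$ nor $K$ is finitely presented.*

*Proof.* Since $G$ is a retract of $K$, it suffices to treat $G$.

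Let $A$ be the free product of the groups $\ell_p$ for $p\in P$. Each $u\in V$ defines an element $[u]\in A$, with $[0]=1$. The finitely generated group $A\rtimes H$ maps onto $G$. The kernel is normally generated by the relators
$$[u][u'][u+u']^{-1}\qquad(u,u'\in V).$$

Suppose $G$ is finitely presented. Then finitely many of these relators suffice. So, for some $r\ge1$, the kernel is normally generated by the set $R$ of relators for which $u,u'$ lie in a common $W(c,r)$. As $R$ is $H$-invariant, we get $A/\langle\!\langle R\rangle\!\rangle\cong V$, which is abelian.

Form a tree of groups over $T$. At a vertex $c$ put $W(c,r)$ or $W(c,r-1)$, whichever is defined. On each edge put the smaller of the two vertex groups, with the inclusion maps. Let $\Lambda$ be the resulting tree product.

A nonzero $u\in\ell_p$ belongs to the group at $c$ exactly when $d(c,p)\le r$. These vertices form a subtree, so $u$ defines a single element of $\Lambda$. This gives a surjection $A\to\Lambda$ that kills $R$. Therefore $\Lambda$ is abelian.

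However, if $(c,r-1)$ is admissible and $c_0,c_1$ are distinct neighbours of $c$, then $\Lambda$ contains
$$W(c_0,r)*_{W(c,r-1)}W(c_1,r).$$
The amalgamated subgroup is proper in both factors, so this group is nonabelian. This is a contradiction. ∎

Now take $q=2$, so that $|S|=7$. Propositions 5 and 6 give the first part of Theorem A.

To count the groups, let $t$ be the nonzero element of $\ell_o$. For a finite set $Y\subset H$,
$$\sum_{h\in Y}ho\in N\quad\Longleftrightarrow\quad\prod_{h\in Y}hth^{-1}=1\text{ in }K.$$
So different subspaces $N$ give different kernels for the surjection $F_4\to K$ defined by $(h_1,h_2,s,t)$. By Lemma 2 there are $2^{\aleph_0}$ such kernels.

A countable group admits only countably many homomorphisms from $F_4$. Hence there are $2^{\aleph_0}$ isomorphism types of $K$. Only countably many finitely generated groups have solvable word problem. This completes the proof of Theorem A. ∎

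**Remark.** For $q=2$, the free group $H$ acts simply transitively on $V\setminus\{0\}$. Thus $G$ is an infinite, finitely generated, *split* sharply 2-transitive group. By [DM, §7.6], there is therefore a near-field whose multiplicative group is free of rank two. The first infinite finitely generated sharply 2-transitive groups, due to André and Guirardel [AG], are non-split. We know of no earlier split example.

## 5. Proof of Theorem B

Let $(c,r)$ be admissible with $r\ge1$, and let $B$ be the ball of radius $r$ about $c$ in $T$. Let $\Gamma(c,r)$ be the subgraph of $\Gamma$ induced on $W(c,r)\times B$.

**Degrees and diameter.** The leaves of $B$ are points, and $\ell_p\subset W(c,r)$ for every point $p\in B$. So vertices over leaves have degree $q$, and the others have degree $q+1$ or $2q$. Projection to $B$ does not increase distances, so the diameter is at least $2r$.

**2-connectedness.** Any two of the trees $\{v\}\times B$ are joined by a switch. Delete a vertex $(v,x)$. The other trees remain connected to one another. Each component of $\{v\}\times(B\setminus\{x\})$ contains a vertex over a leaf of $B$, and so is joined by a switch to another tree.

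**Uniqueness of geodesics.** Consider $(0,x)$ and $(v,y)$ in $\Gamma(c,r)$, with the notation of Theorem 4. Let $z_m$ be the vertex of $[x,y]$ nearest to $c$, and put $r'=r-d(c,z_m)\ge0$. The pair $(z_m,r')$ is admissible.

*Case 1: $v\in W(z_m,r')$.* By Lemma 3 and (i), $U\subset[m-r',m+r']$. So each component $[k-t,k+t]$ of $U$ satisfies $|k-m|+t\le r'$. The corresponding excursion of $\omega_0$ stays within distance $r'$ of $z_m$, hence in $B$. Thus the unique geodesic of $\Gamma$ lies in $\Gamma(c,r)$, and it is the unique geodesic there.

*Case 2: $v\notin W(z_m,r')$.* Then $v\in\ell_p$ for a point $p\in B$ with $\rho:=d(p,z_m)\ge r'+2$.

Any vertex $z\in B$ with $d(z,z_m)>r'$ has $z_m$ as its nearest vertex on $[x,y]$. Otherwise $[c,z]$ would pass through $z_m$ and have length greater than $r$.

Since $v\notin W(z_m,\rho-2)$, every path from $(0,x)$ to $(v,y)$ in $\Gamma(c,r)$ has a switch at distance at least $\rho$ from $z_m$. That switch lies over $m$, so the path has length at least $n+2\rho+1$. Equality requires it to be the only switch, and it then adds $v$ at $p$. So exactly one path attains the bound: move from $x$ to $p$, add $v$, and move to $y$. ∎

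## 6. Rigid triples and boundaries

This section is not needed for Theorems A and B.

### The Webster–Winchester criterion

Three distinct vertices form a *rigid triple* if, for each of them, geodesics to the other two never share a further vertex. A point of the metric (horofunction) boundary is a *Busemann point* if it is the limit of a geodesic ray.

Webster and Winchester [WW, §2] proved the following for connected locally finite graphs. Every boundary point is a Busemann point if and only if, for every pair $a,b$ and all but finitely many $c$, some geodesics from $a$ and $b$ to $c$ share their last edge.

**Proposition 7.** *For a locally finite geodetic Cayley graph, the following are equivalent:*

1. *Every point of the metric boundary is a Busemann point.*
2. *Rigid triples $\{a,b,c\}$ with $a,b$ adjacent have bounded perimeter.*
3. *The group is virtually free.*

*Proof.* Let $a,b$ be adjacent and let $c$ be any vertex. Either one of $[a,c]$, $[b,c]$ contains the other, or they have equal length. In the latter case they first meet at a vertex $c'$ with $\{a,b,c'\}$ rigid, and they coincide afterwards.

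(1)⇒(2). This follows from the criterion, since there are finitely many orbits of edges.

(2)⇒(1). Geodesics from adjacent vertices to a sufficiently distant $c$ have the same last edge. Applying this along a path gives the same conclusion for any fixed pair $a,b$. Now use the criterion.

(2)⇒(3). The geodesics from the identity form a spanning tree. By (2), adjacent vertices are at bounded distance in this tree. So the group is quasi-isometric to a tree, hence virtually free.

(3)⇒(2). Hyperbolic graphs do not contain arbitrarily long isometric cycles. So it suffices to recall the known fact that a triple as in (2) spans an isometric cycle (see [EGPST, Lemma 3.1] and the references there).

Here is a proof. Label the cycle $c=y_0,y_1,\dots,y_{2m}$. Both arcs of length $m$ from $y_0$ are geodesic. If $d(y_1,y_{m+1})<m$, there would be a second geodesic from $y_0$ to $y_{m+1}$. So both arcs of length $m$ from $y_{m+1}$ are geodesic. Since $m+1$ is coprime to $2m+1$, iterating shows that every arc of length $m$ is geodesic. ∎

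The large rigid triples in $\Gamma$ are explicit. Take a line $(z_j)$ as in Lemma 3 with $z_0\in P$, and for $m\ge1$ put
$$a=(0,z_0),\qquad b=(e_0,z_0),\qquad c_m=(e_0+e_{2m},z_m).$$
Let $p_m$ be the point with $e_0+e_{2m}\in\ell_{p_m}$. By Lemma 3, this vector lies in $W(z_m,m)$ but in neither of $W(z_{m\pm1},m-1)$. So $p_m$ lies at distance $m$ from $z_m$, on a branch leaving the line there.

By the proof of Theorem 4, the geodesics from $a$ and $b$ to $c_m$ both have length $3m+1$. Each has one switch, at $p_m$ and $z_{2m}$ respectively. They meet only at $c_m$. Hence $\{a,b,c_m\}$ is a rigid triple of perimeter $6m+3$.

### The conflict with [EGPST]

We refer to the version of [EGPST] dated April 1, 2024. It considers classes of eventually coinciding geodesic rays. It defines $\mathcal U(\xi,r,a)$ as the set of classes whose ray from $a$ agrees with that of $\xi$ for $r$ steps.

Its Theorem 4.8, on which the claim of virtual freeness depends, states that the resulting topology is independent of the basepoint. The proof asserts that if the ray from $a$ to $\xi$ begins with the edge $ab$, then $\mathcal U(\xi,r,b)\subset\mathcal U(\xi,r,a)$. This need not hold, because a geodesic ray from $b$ may cease to be geodesic when the edge $ab$ is prefixed to it.

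In $\Gamma$, take $a,b$ as above. Let $\xi$ be the class of the ray $(e_0,z_j)_{j\ge0}$. Let $\eta_m$ be the class of the ray $(e_0+e_{2m},z_{-j})_{j\ge0}$. The description of geodesics in Theorem 4 gives the following.

- The ray from $a$ to $\xi$ begins with the switch $ab$.
- The ray from $b$ to $\eta_m$ moves to $z_{2m}$, switches, and turns back. It agrees with the ray to $\xi$ for $2m$ steps.
- The ray from $a$ to $\eta_m$ begins by moving towards $p_m$. Its first edge is not $ab$.

So $\eta_m\to\xi$ in the topology based at $b$, but not in the topology based at $a$. Theorem 4.8 of [EGPST] therefore fails for $\Gamma$.

## References

[AG] S. André and V. Guirardel, *Finitely generated simple sharply 2-transitive groups*, arXiv:2212.06020.

[C] A. Carvalho, *A non-plain virtually free group with a strictly 2-geodetic Cayley graph*, arXiv:2610.04491.

[DM] J. D. Dixon and B. Mortimer, *Permutation Groups*, Springer, 1996.

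[EGPST] M. Elder, G. Gardam, A. Piggott, D. Spriano and K. Townsend, *Graphs and groups with unique geodesics*, arXiv:2311.03730.

[EL] A. Etgar and N. Linial, *On the connectivity and diameter of geodetic graphs*, European J. Combin. 116 (2024), 103886; arXiv:2208.06324.

[EP] M. Elder and A. Piggott, *Rewriting systems, plain groups, and geodetic graphs*, Theoret. Comput. Sci. 903 (2022), 134–144.

[EPT] M. Elder, A. Piggott and K. Townsend, *On k-geodetic graphs and groups*, arXiv:2211.13397.

[P] P. Papasoglu, *Geometric methods in group theory*, PhD thesis, Columbia University, 1993.

[Se] J.-P. Serre, *Trees*, Springer, 1980.

[Sh] M. Shapiro, *Pascal's triangles in abelian and hyperbolic groups*, J. Austral. Math. Soc. Ser. A 63 (1997), 281–288.

[WW] C. Webster and A. Winchester, *Busemann points of infinite graphs*, Trans. Amer. Math. Soc. 358 (2006), 4209–4224.
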